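\documentclass[reqno]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\IA}{IA}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\tr}{tr}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Representations of $\Aut(F_n)$]{Representations of $\Aut(F_n)$\\ of Dimension less than $2^n-1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
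We determine, for $n\geq150$, the least dimension of an irreducible complex representation of $\Aut(F_n)$ that does not factor through $\GL_n(\Z)$. It equals $2^n-1$, and the same holds for $\Out(F_n)$ when $n$ is odd. We also describe all irreducible representations of smaller dimension.
\end{abstract}

\maketitle

\section{Introduction}

The finite-dimensional complex representations of $\SL_n(\Z)$, $n\geq3$, have been understood since the work of Bass, Milnor and Serre~\cite{BMS}: each of them agrees with a rational representation of $\SL_n(\C)$ on a subgroup of finite index. Steinberg~\cite{St} derived this directly from the relations between elementary matrices.

Much less is known about the automorphism group $\Aut(F_n)$ of a free group. It maps onto $\GL_n(\Z)$, with kernel denoted by $\IA_n$, and Formanek and Procesi~\cite{FP} proved that it is not linear for $n\geq3$. Its actions on nilpotent quotients of $F_n$ give many representations in which $\IA_n$ is unipotent, but their composition factors all come from $\GL_n(\Z)$. Grunewald and Lubotzky~\cite{GL} obtained representations of a different kind from the homology of subgroups of finite index in $F_n$. Once induced to $\Aut(F_n)$, these have dimension exponential in $n$. This leaves the problem of finding the first dimension in which $\Aut(F_n)$ has an irreducible representation that does not come from $\GL_n(\Z)$.

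Potapchik and Rapinchuk~\cite{PR} classified the representations of $\Aut(F_n)$ of dimension at most $2n-2$. Kielak~\cite{Kie} showed that, for $n\geq6$, the representations of $\Out(F_n)$ of dimension less than $\binom{n+1}2$ factor through $\GL_n(\Z)$. Baumeister, Kielak and Pierro~\cite{BKP} obtained an exponential bound for actions on finite sets. For arbitrary linear representations, the linear bound of~\cite{PR} and the quadratic bound of~\cite{Kie} are the best of which we are aware.

Here we solve the problem for $n\geq150$: the first such dimension is exactly $2^n-1$ (see Theorem~\ref{MT1}). Every irreducible representation of dimension less than $2^n-2$ comes from a rational representation of $\GL_n(\C)$, and dimension $2^n-2$ contributes exactly two others (see Theorem~\ref{MT2}). For all $n\geq11$ we obtain a lower bound of order $2^n/\sqrt n$ (see Theorem~\ref{MT3}).

We follow the scheme by which Bunina and Makadiya~\cite{BM} describe the automorphisms of twisted Chevalley groups over local rings. They pass to the quotient by the radical, where a classical theorem applies. They then normalize diagonal involutions, Weyl elements and root elements, a few blocks at a time, by changes of basis that are trivial modulo the radical and respect the earlier normalizations. For us the three kinds of elements are inversions, permutations and Nielsen automorphisms. The radical is the unipotent radical of a Zariski closure, and the classical theorem is that of Bass, Milnor and Serre. That theorem is at first available only for proper free factors of $F_n$, so we normalize on two overlapping factors and then compare the results.

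Several other ideas are borrowed. The decomposition of a representation under the inversions is a basic tool of~\cite{Kie} and~\cite{BKP}. Lemma~\ref{lem:FP} is a form of the main observation of~\cite{FP}. The induction in Section~\ref{sec:IA} is modelled on the theory of polynomial functors (compare~\cite{DV}), and the groups in Lemma~\ref{lem:frames} are quotients of relative completions in the sense of Hain~\cite{Ha}.

The restriction $n\geq150$ comes from a single estimate for binomial coefficients. We do not find the exact minimum for smaller $n$, nor for $\Out(F_n)$ with $n$ even, and we do not treat positive characteristic.

Section~\ref{sec:prelim} fixes notation and states the results that we quote. Section~\ref{sec:main} contains the examples and the main theorems. In Section~\ref{sec:outline} we reduce Theorem~\ref{MT1} to three steps, which are carried out in Sections~\ref{sec:Nielsen}--\ref{sec:IA}. The other two theorems are deduced in Section~\ref{sec:last}.

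\section{Automorphism Groups of Free Groups}\label{sec:prelim}

\subsection{Generators and relations}

Let $x_1,\dots,x_n$ be a basis of $F_n$, and put $[n]=\{1,\dots,n\}$. For $K\subseteq[n]$ let $F_K=\langle x_i\mid i\in K\rangle$ and $H_K=H_1(F_K;\C)$. We regard $\Gamma_K=\Aut(F_K)$ as a subgroup of $\Gamma=\Aut(F_n)$ fixing the remaining basis elements. We write
\[
\GL_K=\GL(H_K),\qquad \SL_K^{\pm}=\{g\in\GL_K\mid\det g=\pm1\}.
\]
The image of $g\in\Gamma_K$ in $\SL^\pm_K$ is denoted by $\bar g$, and $\IA_K$ is the kernel of $g\mapsto\bar g$.

Automorphisms are composed from right to left. For $w\in F_{[n]\setminus\{i\}}$ and $j\neq i$ we define
\[
R_i(w)\colon x_i\mapsto x_iw,\qquad l_{ij}\colon x_i\mapsto x_jx_i,\qquad \eps_i\colon x_i\mapsto x_i^{-1},
\]
all other basis elements being fixed. The elements $r_{ij}=R_i(x_j)$ and $l_{ij}$ are the \emph{Nielsen automorphisms}, and the $\eps_i$ are the \emph{inversions}. The Nielsen automorphisms are conjugate to each other, and $\Gamma_K$ is generated by the $r_{ij}$ and $\eps_i$ with $i,j\in K$. Permutations of $[n]$ are identified with permutations of the basis. We put
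\[
\kappa_{ij}=r_{ij}l_{ij}^{-1}\colon x_i\mapsto x_j^{-1}x_ix_j .
\]

Each $R_i$ is a homomorphism, and
\begin{gather}
gR_i(w)g^{-1}=R_i(g(w))\qquad(g\in\Gamma_{[n]\setminus\{i\}}),\label{eq:conj}\\
\eps_jr_{ij}\eps_j=r_{ij}^{-1},\qquad \eps_ir_{ij}\eps_i=l_{ij}^{-1},\qquad[r_{ij},l_{ik}]=1.\label{eq:inv}
\end{gather}
If $i\neq j$ and the words $w,w'$ involve neither $x_i$ nor $x_j$, then
\begin{equation}\label{eq:diag}
[R_i(w),R_j(w')]=1,\qquad r_{ij}^{-1}R_j(w)r_{ij}=R_i(w)R_j(w).
\end{equation}

\subsection{Known results}

All representations and modules are finite-dimensional over $\C$, and closures are taken in the Zariski topology.

\begin{thm}[W. Magnus \cite{Ma}; for the last statement see N. Kawazumi \cite{Ka}]\label{thm:Magnus}
Let $|K|\geq3$. The group $\IA_K$ is generated by the elements $\kappa_{ij}$ and $R_i([x_j,x_k])$ with distinct $i,j,k\in K$. It is the normal closure in $\Gamma_K$ of any one $\kappa_{ij}$. Moreover, $H_1(\IA_K;\C)\cong H_K^*\otimes\Lambda^2H_K$ as $\Gamma_K$-modules.
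\end{thm}

\begin{thm}[H. Bass, J. Milnor, J.-P. Serre \cite{BMS}; R. Steinberg \cite{St}]\label{thm:BMS}
Let $k\geq3$. A representation of $\GL_k(\Z)$ in which the elementary matrices are unipotent extends to a rational representation of $\SL^\pm_k(\C)$.
\end{thm}

This follows from the version recalled in the Introduction. Indeed, a unipotent matrix has a unique unipotent $m$-th root, so the two representations agree on all of $\SL_k(\Z)$, which is dense in $\SL_k(\C)$.

\begin{thm}[G. D. Mostow \cite{Mo}]\label{thm:Mostow}
Let $G\to S$ be a surjection of complex linear algebraic groups, with unipotent kernel $U$ and with $S$ reductive, not necessarily connected. Every algebraic homomorphic section over a reductive subgroup of $S$ extends to one over $S$. Any two such sections over $S$ are conjugate under $U$.
\end{thm}

\begin{thm}[see P. H. Tiep, A. E. Zalesskii \cite{TZ}]\label{thm:TZ}
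For $n\geq7$, the group $\SL_n(\FF_2)$ has exactly one nontrivial irreducible representation of dimension at most $2^n-2$. It has dimension $2^n-2$ and is the nontrivial summand of the permutation representation on $\FF_2^n\setminus\{0\}$.
\end{thm}

We shall also use the classical fact that, for $m\geq6$, the alternating group of degree $m$ has no nontrivial representation of dimension less than $m-1$.

\section{Representations of $\Aut(F_n)$ and the Main Theorems}\label{sec:main}

\subsection{Representations coming from $\GL_n(\Z)$}

\begin{defn}
A representation of $\Gamma$ is \emph{standard} if it is the composition of $g\mapsto\bar g$ with a rational representation of $\GL_n(\C)$.
\end{defn}

The character $\det\colon g\mapsto\det\bar g$ is standard. We denote by $\Pi$ the pullback to $\Gamma$ of the representation in Theorem~\ref{thm:TZ}. The representations $\Pi$ and $\Pi\otimes\det$ are not standard, since $r_{12}$ has order two in them. They are distinguished by the action of $\eps_1$.

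\subsection{A representation of dimension $2^n-1$}\label{subsec:Theta}

The group $\Gamma$ permutes transitively the $2^n-1$ subgroups of index two in $F_n$. One of them is the subgroup $N$ with basis
\[
x_2^2,\qquad x_a,\quad x_2^{-1}x_ax_2\qquad(a\neq2).
\]
As in~\cite{GL}, the stabilizer of $N$ acts on $H_1(N;\Z)$. Let $\Theta$ be the representation of $\Gamma$ induced from the determinant of this action.

The group $\IA_n$ stabilizes every subgroup of index two, so it acts in $\Theta$ by diagonal matrices with entries $\pm1$. The element $\kappa_{12}$ interchanges the classes of $x_1$ and $x_2^{-1}x_1x_2$ and fixes the other basis classes. Hence $\Theta(\kappa_{12})$ has the eigenvalue $-1$.

Conjugation by an element of $N$ acts trivially on $H_1(N;\Z)$, and conjugation by $x_2$ has determinant $(-1)^{n-1}$. Therefore $\Theta$ factors through $\Out(F_n)$ when $n$ is odd.

\subsection{Reducible representations}

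Without irreducibility, $\IA_n$ can act nontrivially in much smaller dimension, even for $\Out(F_n)$. Let $n\geq6$ and $H=H_{[n]}$. The action on the Malcev Lie algebra of the free nilpotent group of class two gives a homomorphism
\[
\Gamma\longrightarrow\Hom(H,\Lambda^2H)\rtimes\GL(H)\subseteq\GL(H\oplus\Lambda^2H).
\]
The image of $\IA_n$ spans $\Hom(H,\Lambda^2H)$, while the inner automorphisms span a submodule isomorphic to $H$. Compose with a $\GL(H)$-equivariant projection of $\Hom(H,\Lambda^2H)$ onto a complement of this submodule. The result is a representation of $\Out(F_n)$ of dimension $\binom{n+1}2$ that does not factor through $\GL_n(\Z)$. In particular, Kielak's bound is attained. The examples of Turchin and Willwacher~\cite{TW} have dimension $n(n^2+5)/6$.

\subsection{The main theorems}

\begin{thm}\label{MT1}
Let $n\geq150$. The least dimension of an irreducible complex representation of $\Aut(F_n)$ that does not factor through $\GL_n(\Z)$ is $2^n-1$. If $n$ is odd, the same is true for $\Out(F_n)$.
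\end{thm}

\begin{thm}\label{MT2}
Let $n\geq150$, and let $V$ be a complex representation of $\Aut(F_n)$ with $\dim V<2^n-1$. Then either all composition factors of $V$ are standard, or $V$ is isomorphic to $\Pi$ or $\Pi\otimes\det$.
\end{thm}

\begin{thm}\label{MT3}
Let $n\geq11$, and let $V$ be a complex representation of $\Aut(F_n)$ with
\[
\dim V<\binom{n}{\lceil n/2\rceil-4}.
\]
Then all composition factors of $V$ are standard.
\end{thm}

\section{Outline of the Proof of Theorem~\ref{MT1}}\label{sec:outline}

Let $\varphi\colon\Gamma\to\GL(V)$ be a representation. The inversions are commuting involutions, so
\[
V=\bigoplus_{I\subseteq[n]}V_I,
\]
where $\eps_i$ acts on the \emph{block} $V_I$ as $-1$ if $i\in I$ and as $1$ otherwise. Permutations permute the blocks, whence
\begin{equation}\label{eq:count}
\binom n{|I|}\dim V_I\leq\dim V .
\end{equation}
The \emph{degree} of $V$ is the largest $|I|$ with $V_I\neq0$. Blocks and degree are defined in the same way for $\Gamma_K$-modules. The group $\Gamma_T$ commutes with $\eps_i$ for $i\notin T$. Hence, for $P\subseteq[n]\setminus T$,
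\begin{equation}\label{eq:local}
\bigoplus_{S\subseteq T}V_{P\cup S}\quad\text{is a $\Gamma_T$-submodule.}
\end{equation}

We say that $V$ is \emph{of unipotent type} if the Nielsen automorphisms act unipotently, and in that case we put $X_{ij}=\log\varphi(r_{ij})$. By~\eqref{eq:inv}, this operator anticommutes with $\eps_j$. We call a $\Gamma_K$-module \emph{$\IA$-unipotent} if $\IA_K$ acts trivially on its composition factors. This property is inherited by subquotients, extensions, duals and tensor products, and by restrictions to $\Gamma_L$ for $L\subseteq K$.

\subsection{Reduction to key steps}\label{subsec:steps}

We shall prove the following statements.

\medskip
\noindent\textbf{Step (N).} Let $n\geq11$. If $V$ is irreducible, $\dim V\leq2^n-2$, and $V$ is not of unipotent type, then $\IA_n$ and all $r_{ij}^2$ act trivially.

\medskip
\noindent\textbf{Step (U-1).} Let $n\geq150$. If $V$ is of unipotent type, $\dim V\leq2^n$, and $V_I\neq0$ for some $I$ with $\bigl||I|-n/2\bigr|\leq4$, then $\IA_n$ fixes a nonzero vector.

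\medskip
\noindent\textbf{Step (U-2).} If $V$ is of unipotent type and has degree at most $d$, where $n\geq2d+9$, then $V$ is $\IA$-unipotent.

\medskip
Note that Step~(U-2) places no restriction on the dimension.

Granting these steps, let $V$ be irreducible with $\dim V\leq2^n-2$. We claim that $\IA_n$ acts trivially. By Step~(N), we may assume that $V$ is of unipotent type. The vectors fixed by $\IA_n$ form a submodule, so by Step~(U-1) we may also assume that $V_I=0$ whenever $\bigl||I|-n/2\bigr|\leq4$. By~\eqref{eq:local}, a Nielsen automorphism changes $|I|$ by at most two. Thus
\[
V=\bigoplus_{2|I|\leq n-9}V_I\ \oplus\bigoplus_{2|I|\geq n+9}V_I
\]
is a decomposition into two submodules, and one of them is zero. Tensoring with $\det$ replaces each $I$ by its complement and changes the action neither of $\IA_n$ nor of the Nielsen automorphisms. So Step~(U-2) applies to $V$ or to $V\otimes\det$, and the claim follows.

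The representation $\Theta$ has dimension $2^n-1$ and is not $\IA$-unipotent. By the claim it is irreducible. It factors through $\Out(F_n)$ for odd $n$, and Theorem~\ref{MT1} follows.

\subsection{A lifting lemma}

For a weight $\mu\in\Z^k$ of $\GL_k(\C)$ put $\|\mu\|=\sum|\mu_i|$. We call a rational $\GL_k(\C)$-module \emph{$a$-bounded} if all its weights satisfy $\|\mu\|\leq a$.

\begin{lemma}\label{lem:weights}
\begin{enumerate}[(a)]
\item If $a+b<2k$, every $\SL_k^\pm(\C)$-equivariant linear map from an $a$-bounded module to a $b$-bounded module is $\GL_k(\C)$-equivariant.
\item Let $Y$ be a rational $\SL_k^\pm(\C)$-module of degree at most $d$ with respect to the diagonal sign matrices. If $k\geq d+2$, then $Y$ extends uniquely to a $d$-bounded $\GL_k(\C)$-module.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The characters $t^s$ and $t^{s'}$ by which the scalars act in the two modules satisfy $|s-s'|<2k$. If they agree on the $2k$-th roots of unity, they are equal.

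(b) Uniqueness follows from (a). For existence we may assume that $Y$ is irreducible. Extend it to $\GL_k(\C)$ by letting a scalar $t$ act as $t^s$, for the appropriate $s$ with $-k<s\leq k$. Passing to the dual, we may assume that $0\leq s\leq k$.

Let $\mu$ be a dominant weight of $Y$, and write $\|\mu\|=s+2q$. For $0\leq p\leq q$ with $s+2p\leq k$, let $\nu_p$ be the dominant vector with $s+p$ coordinates $1$, with $p$ coordinates $-1$, and with zeros elsewhere. The sum of its first $i$ coordinates is $\min(i,\,s+p,\,s+k-i)$. The corresponding sum for $\mu$ is at least $i$ if $\mu_i\geq1$, is at least $s+k-i$ if $\mu_{i+1}\leq-1$, and equals $s+q$ otherwise. So $\mu$ dominates $\nu_p$, and $\nu_p$ is a weight of $Y$. It has $s+2p$ odd coordinates, whence $s+2p\leq d$.

Taking $p=0$ gives $s\leq d$. If $s+2q>d$, the least $p$ with $s+2p>d$ satisfies $s+2p\leq d+2\leq k$, a contradiction.
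\end{proof}

Let $\varphi\colon\Gamma_K\to\GL(V)$ be $\IA$-unipotent, of unipotent type and of degree at most $d$, where $d\geq1$ and $|K|\geq d+2$. Let $G_K$ be the closure of $\{(\varphi(g),\bar g)\mid g\in\Gamma_K\}$ in $\GL(V)\times\SL_K^\pm$. Let $U_K$ be the closure of $\varphi(\IA_K)$. It is a unipotent group, which we identify with the normal subgroup $U_K\times1$ of $G_K$.

\begin{defn}
A \emph{frame} for $K$ is a $d$-bounded rational representation $\sigma\colon\GL_K\to\GL(V)$ such that $(\sigma(h),h)\in G_K$ for all $h\in\SL_K^\pm$.
\end{defn}

\begin{lemma}\label{lem:frames}
\begin{enumerate}[(a)]
\item The projection $G_K\to\SL_K^\pm$ is surjective with kernel $U_K$.
\item Every section over a reductive subgroup of $\SL_K^\pm$ extends to a frame. Any two frames are conjugate under $U_K$.
\item If $\sigma$ is a frame, then $\sigma(\GL_K)$ normalizes $U_K$, and the scalars of $\GL_K$ act on the Lie algebra of $U_K$ with strictly positive weights.
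\item An operator commuting with $\varphi(\Gamma_K)$ commutes with $\sigma(\GL_K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The homomorphism $\Gamma_K/\IA_K\to G_K/U_K$ has dense image and sends elementary matrices to unipotent elements. By Theorem~\ref{thm:BMS}, it extends to a surjection $\SL_K^\pm\to G_K/U_K$. Its composition with the projection to $\SL_K^\pm$ is the identity.

(b) By Theorem~\ref{thm:Mostow}, the section extends to $\SL_K^\pm$. On the diagonal sign matrices this extension is conjugate to the section given by the $\varphi(\eps_i)$, so it has degree at most $d$. Both assertions now follow from Theorem~\ref{thm:Mostow} and Lemma~\ref{lem:weights}.

(c) Let $\mathfrak u$ be the Lie algebra of $U_K$, and let $M$ be a $\sigma(\SL_K^\pm)$-invariant complement of $[\mathfrak u,\mathfrak u]$. Then $M$ generates $\mathfrak u$. By Theorem~\ref{thm:Magnus}, it is a quotient of $H_K^*\otimes\Lambda^2H_K$. The resulting map
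\[
(H_K^*\otimes\Lambda^2H_K)\otimes V\longrightarrow V
\]
is $\GL_K$-equivariant by Lemma~\ref{lem:weights}(a), because $(d+3)+d<2|K|$. So $M$ is invariant under $\sigma(\GL_K)$, and the scalars act on it with weight one.

(d) Such an operator commutes with $\sigma(\SL_K^\pm)$, and Lemma~\ref{lem:weights}(a) applies.
\end{proof}

\section{The Images of the Nielsen Automorphisms}\label{sec:Nielsen}

In this section we carry out Step~(N). The first lemma holds for every representation and will be used again in Section~\ref{sec:IA}.

\begin{lemma}\label{lem:FP}
Let $i\notin K$ and $|K|\leq n-2$. In the semisimplification of the representation $\varphi\circ R_i$ of $F_K$, the identity component of the closure of the image is a torus. In particular, if $\varphi(R_i(w))$ is unipotent, then $w$ acts trivially in the semisimplification.
\end{lemma}

\begin{proof}
Choose $j\notin K\cup\{i\}$. The representations $\alpha=\varphi\circ R_i$ and $\beta=\varphi\circ R_j$ of $F_K$ commute. They are isomorphic to each other and, by~\eqref{eq:diag}, to their pointwise product. Let $\mathfrak s$ be a semisimple subalgebra of the Lie algebra of the closure of $(\alpha,\beta)(F_K)$. The two projections give commuting representations $a,b$ of $\mathfrak s$ on $V$ with $a\cong b\cong a+b$.

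Since $\mathfrak s=[\mathfrak s,\mathfrak s]$, we have $\tr(a(y)b(y))=0$ for $y\in\mathfrak s$. Hence
\[
\tr a(y)^2+\tr b(y)^2=\tr(a(y)+b(y))^2=\tr b(y)^2 .
\]
So the trace form of $a$ vanishes, and $a=b=0$. Thus the closure of $\alpha(F_K)$ is virtually solvable. In the semisimplification it is also reductive, and the assertion follows.
\end{proof}

For the rest of this section, $n$ and $V$ are as in Step~(N).

\subsection{Eigenvalues}

\begin{lemma}\label{lem:comm}
The operators $\varphi(R_i([x_j,x_k]))$ are unipotent.
\end{lemma}

\begin{proof}
Write $[n]=A\sqcup C$ with $i\in A$, $j,k\in C$ and $|C|=4$. Suppose that the assertion fails. Then some power $w$ of $[x_j,x_k]$ satisfies $\tr\varphi(R_i(w))\neq\dim V$. By~\eqref{eq:diag}, the products $\prod_{a\in S}R_a(w)$ with $\emptyset\neq S\subseteq A$ are all conjugate to $R_i(w)$. Therefore
\[
\tr\prod_{a\in A}\bigl(1-\varphi(R_a(w))\bigr)=\dim V-\tr\varphi(R_i(w))\neq0 .
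\]
It follows that the direct product $\prod_{a\in A}R_a(F_C)$ has a composition factor $Y=\bigotimes_{a\in A}Y_a$ in $V$ such that $w$ acts nontrivially on every irreducible $F_C$-module $Y_a$. As $w\in[F_C,F_C]$, each $Y_a$ has dimension at least two. As $3^{n-4}>2^n$, some $Y_a$ has dimension exactly two.

The images in $\GL(Y_a)$ of some two basis elements $x,y$ of $F_C$ do not commute. By Lemma~\ref{lem:FP}, they generate a completely reducible group. This group is therefore irreducible, and it has at least six elements. Multiply the other two basis elements of $F_C$ by words in $x,y$. These automorphisms produce at least $36$ different twists of $Y_a$, all with the same restriction to $\langle x,y\rangle$. By Schur's lemma they are pairwise non-isomorphic. By~\eqref{eq:conj}, the corresponding twists of $Y$ are composition factors of $V$. Thus $\dim V\geq36\cdot2^{n-4}>2^n$, a contradiction.
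\end{proof}

Let $i\notin K$ and $|K|=n-2$. By Lemmas~\ref{lem:FP} and~\ref{lem:comm}, the composition factors of $\varphi\circ R_i$ on $F_K$ are characters. They are permuted by $\Gamma_K$. If one of them took a value other than $\pm1$ at some $x_a$, the substitutions $x_b\mapsto x_bx_a^{t_b}$ $(b\neq a)$ would produce at least $3^{n-3}>2^n$ characters. Hence they all take values in $\{\pm1\}$.

\subsection{Semisimple and unipotent parts}

Keep $i$ and $K$ as above, and put $k=n-2$. Let $N$ be the kernel of $F_K\to Q=H_1(F_K;\FF_2)$. We have shown that the closure $U$ of $\varphi(R_i(N))$ is unipotent. By~\eqref{eq:conj}, the group $\Gamma_K$ acts on its Lie algebra $\mathfrak n$.

\begin{lemma}\label{lem:nilp}
The $\Gamma_K$-module $\mathfrak n/[\mathfrak n,\mathfrak n]$ is a quotient of $H_K$. The closure of $\varphi(R_i(F_K))$ is the direct product of $U$ and an elementary abelian $2$-group.
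\end{lemma}

\begin{proof}
The module $\mathfrak n/[\mathfrak n,\mathfrak n]$ is a quotient of $H_1(N;\C)$. The inner automorphisms of $F_K$ act on the latter through $Q$, and decompose it as
\[
H_1(N;\C)=H_K\oplus\bigoplus_{\psi\neq1}H^\psi ,
\]
where $\psi$ runs over the nontrivial characters of $Q$. Here $H^\psi$ is the $(-1)$-eigenspace of the deck transformation on $H_1(\ker\psi;\C)$. The group $\Gamma_K$ permutes these characters doubly transitively.

For $a\in K$, let $\psi_a$ be the character equal to $-1$ on $x_a$ and to $1$ on the other basis elements. The space $H^{\psi_a}$ has the basis $[x_b]-[x_ax_bx_a^{-1}]$ $(b\neq a)$, on which $\Gamma_{K\setminus\{a\}}$ acts as $\GL_{k-1}(\Z)$. So the $\Gamma_K$-module $\bigoplus_{\psi\neq1}H^\psi$ is irreducible.

Suppose that it survives in $\mathfrak n/[\mathfrak n,\mathfrak n]$. The Lie algebra $\mathfrak g$ of the closure of $\varphi(\Gamma_K)$ then acts on each $H^\psi$. The stabilizer of $\psi$ preserves a lattice in $H^\psi$, so the image of $\mathfrak g$ is exactly $\mathfrak{sl}(H^\psi)$. By double transitivity, the kernels of these actions are either all equal or pairwise distinct. For distinct $a,b,c\in K$, the element $r_{ba}^2$ acts trivially on $H^{\psi_a}$ and with infinite order on $H^{\psi_c}$. So the kernels are distinct, and $\mathfrak g$ maps onto $\bigoplus_\psi\mathfrak{sl}(H^\psi)$. Comparing ranks gives
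\[
\dim V\geq(2^k-1)(k-2)>2^n,
\]
a contradiction. This proves the first assertion.

By Theorem~\ref{thm:Mostow}, the closure of $\varphi(R_i(F_K))$ is $U\rtimes S$, with $S$ a quotient of $Q$. The finite group $S$ acts trivially on $\mathfrak n/[\mathfrak n,\mathfrak n]$, hence on $\mathfrak n$.
\end{proof}

Let $\varphi(r_{ij})=s_{ij}u_{ij}$ and $\varphi(l_{ij})=s'_{ij}u'_{ij}$ be the Jordan decompositions, with $u_{ij}$ and $u'_{ij}$ unipotent. Lemma~\ref{lem:nilp} and conjugation by $\eps_i$ give the following facts.
\begin{enumerate}
\item[\textbf{(J1)}] The operator $s_{ij}$ is an involution commuting with every $\varphi(r_{ik})$. The semisimple and unipotent parts of $\varphi(r_{ij}r_{ik})$ are $s_{ij}s_{ik}$ and $u_{ij}u_{ik}$.
\item[\textbf{(J2)}] If $a,b\neq i$, then $s_{ab}$ commutes with $u_{ij}$ and $u'_{ij}$.
\end{enumerate}
For (J2), choose $K$ containing $a,b,j$. Then $r_{ab}$ acts unipotently on $\mathfrak n/[\mathfrak n,\mathfrak n]$, hence on $\mathfrak n$, and so $s_{ab}$ acts trivially on $\mathfrak n$.

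\begin{lemma}\label{lem:u=1}
All $u_{ij}$ and $u'_{ij}$ are trivial.
\end{lemma}

\begin{proof}
For a partition $[n]=A\sqcup C$ with $|A|=2$, let $S_A$ be the group generated by the commuting involutions $s_{ac}$ $(a\in A,\ c\in C)$. It is a quotient of the additive group of $2\times(n-2)$ matrices over $\FF_2$. By \eqref{eq:conj}, \eqref{eq:diag} and (J1), it is normalized by $\Gamma_C$ and by the two elements $r_{aa'}$ with $A=\{a,a'\}$. These act by column and row operations modulo two. Hence the orbit of a nontrivial character of $S_A$ has at least $3(2^{n-2}-1)$ elements, this being the number of matrices of rank one. That is more than half of $\dim V$. So every nontrivial character of $S_A$ has multiplicity at most one in $V$.

Let $E_{ij}$ be the $(-1)$-eigenspace of $s_{ij}$. If $i\in A$ and $j\in C$, it is a sum of one-dimensional eigenspaces of $S_A$. A unipotent operator commuting with $S_A$ therefore fixes $E_{ij}$ pointwise. We deduce that all $u_{km}$ and $u'_{km}$ fix $E_{ij}$ pointwise.

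\smallskip
\noindent\textbf{Case $k\neq j$.} Choose $A$ containing $i$ and $k$ but not $j$. By (J1), (J2) and~\eqref{eq:inv}, both $u_{km}$ and $u'_{km}$ commute with $S_A$.

\smallskip
\noindent\textbf{Case $k=j$, $m\neq i$.} Choose $A$ containing $i$ but neither $j$ nor $m$. The elements $r_{jm}^2$ and $l_{jm}^2$ of $\Gamma_C$ act trivially on homology modulo two, so their images commute with $S_A$. These images are the squares of $u_{jm}$ and $u'_{jm}$. Hence $u_{jm}$ and $u'_{jm}$ commute with $S_A$.

\smallskip
\noindent\textbf{Case $k=j$, $m=i$.} Choose $a\neq i,j$. By~\eqref{eq:conj}, we have $r_{ai}r_{ja}r_{ai}^{-1}=r_{ja}r_{ji}$. Taking unipotent parts and using (J1) and (J2), we get
\[
u_{ai}u_{ja}u_{ai}^{-1}=u_{ja}u_{ji}.
\]
By the previous cases, $u_{ji}$ fixes $E_{ij}$ pointwise. Conjugation by $\eps_j$, which preserves $E_{ij}$, gives the same for $u'_{ji}$.

\smallskip
Conjugating by $\eps_i$, we obtain the same conclusion for the $(-1)$-eigenspace $E'_{ij}$ of $s'_{ij}$. Let $E$ be the sum of all $E_{ij}$ and $E'_{ij}$. It is nonzero, because $V$ is not of unipotent type, and it is invariant under the inversions. A Nielsen automorphism acts on $E$ as its semisimple part $s$, and $(s-1)V\subseteq E$. Thus $E$ is a submodule, and $E=V$.
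\end{proof}

\subsection{Conclusion}

By Lemmas~\ref{lem:nilp} and~\ref{lem:u=1}, the group $\varphi(R_i(F_K))$ is an elementary abelian $2$-group whenever $i\notin K$ and $|K|\leq n-2$. In particular, $r_{ij}^2$, $\kappa_{ij}^2$ and $R_i([x_j,x_k])$ act trivially.

Let $i,j,k$ be distinct. Then $\varphi(\kappa_{ij})$ commutes with the images of $\eps_i$, $\eps_k$ and $r_{ik}$. It also commutes with $\varphi(r_{ki})$, because
\[
\kappa_{ij}r_{ki}\kappa_{ij}^{-1}=R_k(x_j^{-1}x_ix_j).
\]
So it commutes with $\varphi(\Gamma_{\{i,k\}})$, and in particular with the transposition $(i\,k)$. Hence $z_j=\varphi(\kappa_{ij})$ does not depend on $i$.

Since $\kappa_{ij}$ and $\kappa_{km}$ commute for distinct $i,j,k,m$, the $z_j$ commute. By Theorem~\ref{thm:Magnus}, they generate $\varphi(\IA_n)$. Choosing the first index of $\kappa$ different from all others involved, we see that conjugation by $r_{jm}$ sends $z_j$ to $z_jz_m$ and fixes the remaining $z_k$. Thus $\varphi(\IA_n)$ is a quotient of the natural $\SL_n(\FF_2)$-module $\FF_2^n$. If it were nontrivial, all $2^n-1$ nontrivial characters of $\FF_2^n$ would occur in $V$. This is impossible, and Step~(N) is proved.

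\section{The Images of $\kappa_{ij}$ on the Middle Blocks}\label{sec:middle}

In this section we carry out Step~(U-1). We start with a trace identity.

\begin{lemma}\label{lem:trace}
In a $\Gamma_{\{1,2\}}$-module of unipotent type, the transposition $(1\,2)$ and the inversion $\eps_1$ have the same trace.
\end{lemma}

\begin{proof}
The automorphism $r_{21}\eps_1$ interchanges the elements of the basis $x_2,\ x_2x_1$, so it is conjugate to $(1\,2)$. The nilpotent operator $X_{21}$ anticommutes with $\eps_1$, so $X_{21}^m\varphi(\eps_1)$ is nilpotent for $m\geq1$. Hence $\tr\varphi(r_{21}\eps_1)=\tr\varphi(\eps_1)$.
\end{proof}

Let $V$ and $I$ be as in Step~(U-1), and put $p=|I|$.

\subsection{The action of permutations}

Suppose that $\bigl||J|-p\bigr|\leq5$, so that $\bigl||J|-n/2\bigr|\leq9$. As $n\geq150$,
\[
\binom n{|J|}\geq\binom n{\lfloor n/2\rfloor}\prod_{t=1}^9\frac{76-t}{75+t}\geq\frac13\binom n{\lfloor n/2\rfloor}\geq\frac{2^n}{3\sqrt{2n+2}} .
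\]
By~\eqref{eq:count}, we have $\dim V_J\leq3\sqrt{2n+2}<n/2-10$. Both $J$ and its complement have at least $n/2-9$ elements. Therefore
\begin{equation}\label{eq:alt}
\Alt(J)\times\Alt([n]\setminus J)\ \text{ acts trivially on $V_J$ whenever }\bigl||J|-p\bigr|\leq5 .
\end{equation}
For such $J$, all transpositions of $J$ induce one and the same operator $t_J$ on $V_J$. Likewise all transpositions of $[n]\setminus J$ induce one operator $t'_J$. These two operators commute and have square one.

\begin{lemma}\label{lem:sign}
If $\bigl||J|-p\bigr|\leq2$, then $t_Jt'_J=-1$.
\end{lemma}

\begin{proof}
Suppose that $t_J$ and $t'_J$ have a common eigenvector with the same eigenvalue $\eta=\pm1$. After renumbering, we may assume that $1,2\in J$ if $\eta=1$, and that $1,2\notin J$ if $\eta=-1$. Put $P=J\setminus\{1,2\}$.

Choose a transposition of $P$ and a transposition of $[n]\setminus(P\cup\{1,2\})$. Both commute with $\Gamma_{\{1,2\}}$. So the subspace $Y$ of
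\[
V_P\oplus V_{P\cup\{1\}}\oplus V_{P\cup\{2\}}\oplus V_{P\cup\{1,2\}}
\]
on which both act as $\eta$ is a $\Gamma_{\{1,2\}}$-module. Let $m_0=\dim(Y\cap V_P)$ and $m_2=\dim(Y\cap V_{P\cup\{1,2\}})$. The transposition $(1\,2)$ acts as $\eta$ on these two summands of $Y$ and interchanges the other two. Lemma~\ref{lem:trace} gives
\[
\eta(m_0+m_2)=m_0-m_2 .
\]
Thus $m_2=0$ if $\eta=1$, and $m_0=0$ if $\eta=-1$. In either case $Y\cap V_J=0$, a contradiction.
\end{proof}

\subsection{Construction of a fixed vector}

By~\eqref{eq:inv}, the operator $\varphi(\kappa_{ij})$ is unipotent, with logarithm
\[
c_{ij}=X_{ij}+\varphi(\eps_i)X_{ij}\varphi(\eps_i).
\]
This operator anticommutes with $\eps_j$ and commutes with the other inversions. So it maps $V_J$ to $V_{J\triangle\{j\}}$, where $\triangle$ is the symmetric difference. Operators $c_{ij}$ with disjoint pairs of indices commute. The \emph{type} of a pair $(i,j)$ records whether $i\in I$ and whether $j\in I$, so that there are four types.

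\begin{lemma}\label{lem:square}
If $(i,j)$ and $(k,m)$ are disjoint pairs of the same type, then $c_{ij}c_{km}V_I=0$.
\end{lemma}

\begin{proof}
The permutation $(i\,k)(j\,m)$ commutes with the map $c_{ij}c_{km}\colon V_I\to V_{I\triangle\{j,m\}}$. One of the sets $I$ and $I\triangle\{j,m\}$ contains all or none of $i,j,k,m$. On its block the permutation acts as $1$, by~\eqref{eq:alt}. The other set contains exactly one of $\{i,k\}$ and $\{j,m\}$. On its block the permutation acts as $-1$, by Lemma~\ref{lem:sign}. So the map is zero.
\end{proof}

Apply to a nonzero vector of $V_I$ as many operators $c_{ij}$ with pairwise disjoint pairs as is possible without obtaining zero, and call the result $v$. By Lemma~\ref{lem:square}, each type is used at most once. Two types increase the size of the index set by one, and two decrease it by one. Hence $v\in V_{I'}$ with $\bigl||I'|-p\bigr|\leq2$. The set $D$ of indices used has at most eight elements, and $c_{ij}v=0$ whenever $i,j\notin D$.

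Let $T$ be a set of three indices disjoint from $D$, and let $Y$ be the span of $\varphi(\Gamma_T)v$. This space is invariant under all inversions. By~\eqref{eq:local}, it is a sum of subspaces $Y\cap V_J$ with $\bigl||J|-p\bigr|\leq5$. If $i,j\notin D\cup T$, then $c_{ij}$ commutes with $\Gamma_T$ and so annihilates $Y$.

Any pair of indices can be moved off $D\cup T$ by an element of $\Alt(J)\times\Alt([n]\setminus J)$. By~\eqref{eq:alt}, it follows that every $c_{ij}$ annihilates $Y\cap V_J$, and hence $Y$. In particular, the $\kappa_{ij}$ with $i,j\in T$ act trivially on the $\Gamma_T$-module $Y$. By Theorem~\ref{thm:Magnus}, the group $\IA_T$ fixes $v$.

Applying~\eqref{eq:alt} to $V_{I'}$, we see that $\IA_T$ fixes $v$ for every set $T$ of three indices. These groups generate $\IA_n$, and Step~(U-1) is proved.

\section{The Image of $\IA_n$}\label{sec:IA}

We prove Step~(U-2) by induction on $d$, for all $n\geq2d+9$ at once. If $d=0$, the inversions act trivially. Since $X_{ij}$ anticommutes with $\eps_j$, it vanishes, and $V$ is trivial. From now on, $d\geq1$.

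\subsection{Modules of degree one}

\begin{lemma}\label{lem:deg1}
Let $m\geq4$, and let $Y$ be an $\Aut(F_m)$-module of unipotent type and degree at most one. Write $Y_a=Y_{\{a\}}$. If $y\in Y_j$ and the component of $X_{ij}y$ in $Y_i$ is zero, then $y\in X_{ij}Y_i$.
\end{lemma}

\begin{proof}
The operator $X_{ij}$ changes an index set by $\{j\}$ or by $\{i,j\}$. Hence
\[
X_{ij}(Y_\emptyset\oplus Y_i)\subseteq Y_j,\qquad X_{ij}Y_j\subseteq Y_\emptyset\oplus Y_i,\qquad X_{ij}Y_a=0\quad(a\neq i,j).
\]
Lemma~\ref{lem:trace}, applied to $Y_\emptyset\oplus Y_1\oplus Y_2$, shows that $(1\,2)$ has trace $\dim Y_\emptyset$ on $Y_\emptyset$. So all permutations act trivially on $Y_\emptyset$, and the subspace $Z=Y_\emptyset\cap\ker X_{ij}$ does not depend on $i,j$.

We have $X_{12}X_{34}Y_4=X_{34}X_{12}Y_4=0$ and $X_{12}Y_3=0$. Thus $X_{34}Y_4\subseteq Z\oplus Y_3$, and similarly for all other pairs of indices. It follows that $Z$ and $Z\oplus\bigoplus_aY_a$ are submodules.

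On their quotient $\bigoplus_aY_a$, the operator $c_{ij}=\log\varphi(\kappa_{ij})$ vanishes, because it changes the size of an index set by one. So this quotient is a module for $\GL_m(\Z)$. By Theorem~\ref{thm:BMS} and Lemma~\ref{lem:weights}(b), it is a direct sum of copies of the natural module and of its dual. In each of these two modules, the sequence $Y_i\to Y_j\to Y_i$ given by $X_{ij}$ is exact in the middle. The lemma follows.
\end{proof}

\subsection{Restriction to a free factor}

\begin{lemma}\label{lem:restrict}
If $|K|\leq n-2$, then $V$ is $\IA$-unipotent as a $\Gamma_K$-module.
\end{lemma}

\begin{proof}
We may take $K=[n-2]$. Since $n-2\geq2(d-1)+9$, the induction hypothesis applies to $\Gamma_K$-modules of degree at most $d-1$. Write $V=V^+\oplus V^-$ for the eigenspaces of $\eps_n$. These are $\Gamma_K$-modules. The module $V^-$ has degree at most $d-1$, so it is $\IA$-unipotent.

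Let $\mathcal E$ be the linear span of $\varphi(R_n(F_K))$, with $\Gamma_K$ acting by conjugation. By Lemma~\ref{lem:FP}, the group $\varphi(R_n(F_K))$ is unipotent. So $\mathcal E$ is a quotient of $\C[F_K]/\mathfrak a^s$ for some $s$, where $\mathfrak a$ is the augmentation ideal. As $\mathfrak a^t/\mathfrak a^{t+1}\cong H_K^{\otimes t}$, the module $\mathcal E$ is $\IA$-unipotent. It contains $X_{ni}$ for all $i\in K$.

The action of $\mathcal E$, followed by projection to $V^+$ or $V^-$, gives $\Gamma_K$-equivariant maps
\[
\mathcal E\otimes V^-\longrightarrow V^+,\qquad V^+\longrightarrow\Hom(\mathcal E,V^-).
\]
Let $B$ be the image of the first map and $Z$ the kernel of the second. Both $B$ and $V^+/Z$ are $\IA$-unipotent. It remains to show that $Z/(Z\cap B)$ has degree at most $d-1$.

Let $y$ lie in the block of the $\Gamma_K$-module $Z$ indexed by a set $I\subseteq K$ with $|I|=d$. As $V$ has degree at most $d$, we have $y\in V_I$. Choose $i\in I$ and put $P=I\setminus\{i\}$. The space $\bigoplus_{J\supseteq P}V_J$ is a $\Gamma_{[n]\setminus P}$-module of degree at most one. Since $y\in Z$, the component of $X_{ni}y$ in $V_{P\cup\{n\}}$ is zero. By Lemma~\ref{lem:deg1},
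\[
y\in X_{ni}V_{P\cup\{n\}},
\]
and hence $y\in B$, as required.
\end{proof}

\subsection{Comparison of frames}

By Lemma~\ref{lem:restrict}, frames exist for every $K$ with $d+2\leq|K|\leq n-2$. Suppose that $L\subseteq K$ and $|L|\geq d+2$. If a frame for $K$ agrees on $\SL_L^\pm$ with a frame for $L$, then the two agree on $\GL_L$, by Lemma~\ref{lem:weights}(a). Frames for disjoint sets commute, by two applications of Lemma~\ref{lem:frames}(d).

Fix an index $i$. Let $L\subseteq[n]\setminus\{i\}$ with $d+2\leq|L|\leq n-3$. We call a frame $\sigma$ for $L\cup\{i\}$ \emph{adapted} if its restriction to $\GL_L$ is a frame for $L$. Adapted frames exist by Lemma~\ref{lem:frames}(b).

For a set of indices $S$, let $e_S(t)$ be the diagonal matrix with entries $t$ on $S$ and $1$ elsewhere. For $a\in\Z$, let $\mathcal F^a(\sigma)$ be the sum of the weight spaces of $\sigma\circ e_{\{i\}}$ in $V$ with weight at least $a$.

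\begin{lemma}\label{lem:compare}
Let $L,L'$ be disjoint subsets of $[n]\setminus\{i\}$, each with at least $d+2$ elements, such that $|L|+|L'|\leq n-3$. If $\sigma$ and $\sigma'$ are adapted frames for $L\cup\{i\}$ and $L'\cup\{i\}$, then $\mathcal F^a(\sigma)=\mathcal F^a(\sigma')$ for all $a$.
\end{lemma}

\begin{proof}
Put $K=L\cup\{i\}\cup L'$. The commuting frames $\sigma$ and $\sigma'|_{\GL_{L'}}$ define a section of $G_K$ over $\SL^\pm_{L\cup\{i\}}\times\SL^\pm_{L'}$. So they extend to a frame $\tau$ for $K$. In the same way, $\sigma|_{\GL_L}$ and $\sigma'$ extend to a frame $\tau'$ for $K$.

By Lemma~\ref{lem:frames}(b), we have $\tau'=u\tau u^{-1}$ with $u\in U_K$. The two frames agree on $\GL_L\times\GL_{L'}$, so $\log u$ has weight zero for $\tau\circ e_L$ and $\tau\circ e_{L'}$. By Lemma~\ref{lem:frames}(c), it is a sum of vectors of positive weight for $\tau\circ e_K$. It is therefore a sum of vectors of positive weight for $\tau\circ e_{\{i\}}=\sigma\circ e_{\{i\}}$. Hence
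\[
\mathcal F^a(\sigma')=u\,\mathcal F^a(\sigma)=\mathcal F^a(\sigma).\qedhere
\]
\end{proof}

\subsection{Conclusion}

As $n\geq2d+9$, we can write $[n]=L\sqcup\{i\}\sqcup L'$ with $|L|,|L'|\geq d+4$. Choose adapted frames $\sigma$ for $L\cup\{i\}$ and $\sigma'$ for $L'\cup\{i\}$. Let $L_0$ and $L_0'$ be obtained from $L$ and $L'$ by deleting two elements from each. Apply Lemma~\ref{lem:compare} to the pairs $(L,L_0')$, $(L_0,L_0')$ and $(L_0,L')$. This shows that $\mathcal F^a(\sigma)=\mathcal F^a(\sigma')$, and we denote this subspace by $\mathcal F^a$.

The one-parameter group
\[
z(t)=\sigma(e_L(t))\,\sigma'(e_{L'}(t))
\]
commutes with both $\sigma\circ e_{\{i\}}$ and $\sigma'\circ e_{\{i\}}$. Let $V[b]$ be its weight space of weight $b$, and put
\[
\mathcal T^a=\bigoplus_{b\in\Z}\bigl(V[b]\cap\mathcal F^{a-b}\bigr).
\]
Then $\mathcal T^a$ is the sum of the weight spaces of weight at least $a$ for each of the two one-parameter groups
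\[
\sigma(e_{L\cup\{i\}}(t))\,\sigma'(e_{L'}(t))\qquad\text{and}\qquad\sigma(e_L(t))\,\sigma'(e_{L'\cup\{i\}}(t)).
\]

The first of these commutes with $\sigma(\GL_{L\cup\{i\}})$. By Lemma~\ref{lem:frames}(c) and (d), it acts with positive weights on the Lie algebra of $U_{L\cup\{i\}}$. By Lemma~\ref{lem:frames}(a),
\[
\varphi(\Gamma_{L\cup\{i\}})\subseteq\sigma(\GL_{L\cup\{i\}})\,U_{L\cup\{i\}} .
\]
Hence $\Gamma_{L\cup\{i\}}$ preserves every $\mathcal T^a$, and $\IA_{L\cup\{i\}}$ acts trivially on $\mathcal T^a/\mathcal T^{a+1}$. The second one-parameter group shows in the same way that $\Gamma_{L'\cup\{i\}}$ preserves every $\mathcal T^a$.

The subgroup generated by $\Gamma_{L\cup\{i\}}$ and $\Gamma_{L'\cup\{i\}}$ contains all permutations, all inversions and a Nielsen automorphism, so it is $\Gamma$. Thus the $\mathcal T^a$ form a finite filtration of $V$ by $\Gamma$-submodules. The kernel of the action on each quotient $\mathcal T^a/\mathcal T^{a+1}$ is a normal subgroup containing some $\kappa_{jk}$. By Theorem~\ref{thm:Magnus}, it contains $\IA_n$. This finishes the induction and proves Step~(U-2).

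\section{Proof of Theorem~\ref{MT2} and Theorem~\ref{MT3}}\label{sec:last}

\begin{lemma}\label{lem:Pi}
A representation satisfying the hypotheses of Step~{\rm(N)} is isomorphic to $\Pi$ or $\Pi\otimes\det$.
\end{lemma}

\begin{proof}
By Step~(N), it factors through the quotient of $\GL_n(\Z)$ by the normal closure of the squares of the elementary matrices. By~\cite{BMS}, this normal closure is the congruence subgroup of level two in $\SL_n(\Z)$. So the quotient is $\SL_n(\FF_2)\times\{\pm1\}$. The first factor acts nontrivially, because the representation is not of unipotent type. Now apply Theorem~\ref{thm:TZ}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MT2}]
Let $Y$ be a composition factor of $V$. If $Y$ is not of unipotent type, it is $\Pi$ or $\Pi\otimes\det$ by Lemma~\ref{lem:Pi}. Then $\dim Y=2^n-2$, and so $Y=V$.

Suppose that $Y$ is of unipotent type. By Theorem~\ref{MT1}, it factors through $\GL_n(\Z)$. By Theorem~\ref{thm:BMS}, it extends to an irreducible rational representation of $\SL_n^\pm(\C)$. The scalar matrices in this group act by a character, which extends to $\C^\times$. Thus $Y$ extends to $\GL_n(\C)$ and is standard.
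\end{proof}

\begin{proof}[Proof of Theorem~\ref{MT3}]
Let $Y$ be a composition factor of $V$. Since $\dim Y<2^n-2$, Lemma~\ref{lem:Pi} shows that $Y$ is of unipotent type. By~\eqref{eq:count} and the bound on $\dim V$, we have $Y_I=0$ whenever $\bigl||I|-n/2\bigr|\leq4$. As in Subsection~\ref{subsec:steps}, Step~(U-2) applies to $Y$ or to $Y\otimes\det$. Hence $\IA_n$ acts trivially on $Y$, and $Y$ is standard as in the preceding proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BMS} H. Bass, J. Milnor and J.-P. Serre, \emph{Solution of the congruence subgroup problem for $\SL_n$ $(n\geq3)$ and $\mathrm{Sp}_{2n}$ $(n\geq2)$}, Publ. Math. IH\'ES \textbf{33} (1967), 59--137.

\bibitem{BKP} B. Baumeister, D. Kielak and E. Pierro, \emph{On the smallest non-abelian quotient of $\Aut(F_n)$}, Proc. London Math. Soc. (3) \textbf{118} (2019), 1547--1591.

\bibitem{BM} E. I. Bunina and D. H. Makadiya, \emph{Automorphisms of twisted Chevalley groups of type ${}^2A_\ell$ $(\ell\geq5)$ over local rings}, arXiv:2607.22284.

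\bibitem{DV} A. Djament and C. Vespa, \emph{Foncteurs faiblement polynomiaux}, Int. Math. Res. Not. IMRN (2019), no.~2, 321--391.

\bibitem{FP} E. Formanek and C. Procesi, \emph{The automorphism group of a free group is not linear}, J. Algebra \textbf{149} (1992), 494--499.

\bibitem{GL} F. Grunewald and A. Lubotzky, \emph{Linear representations of the automorphism group of a free group}, Geom. Funct. Anal. \textbf{18} (2009), 1564--1608.

\bibitem{Ha} R. Hain, \emph{Completions of mapping class groups and the cycle $C-C^-$}, Contemp. Math. \textbf{150} (1993), 75--105.

\bibitem{Ka} N. Kawazumi, \emph{Cohomological aspects of Magnus expansions}, arXiv:math/0505497.

\bibitem{Kie} D. Kielak, \emph{Outer automorphism groups of free groups: linear and free representations}, J. London Math. Soc. (2) \textbf{87} (2013), 917--942.

\bibitem{Ma} W. Magnus, \emph{\"Uber $n$-dimensionale Gittertransformationen}, Acta Math. \textbf{64} (1935), 353--367.

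\bibitem{Mo} G. D. Mostow, \emph{Fully reducible subgroups of algebraic groups}, Amer. J. Math. \textbf{78} (1956), 200--221.

\bibitem{PR} A. Potapchik and A. Rapinchuk, \emph{Low-dimensional linear representations of $\Aut F_n$, $n\geq3$}, Trans. Amer. Math. Soc. \textbf{352} (2000), 1437--1451.

\bibitem{St} R. Steinberg, \emph{Some consequences of the elementary relations in $\SL_n$}, Contemp. Math. \textbf{45} (1985), 335--350.

\bibitem{TZ} P. H. Tiep and A. E. Zalesskii, \emph{Minimal characters of the finite classical groups}, Comm. Algebra \textbf{24} (1996), 2093--2167.

\bibitem{TW} V. Turchin and T. Willwacher, \emph{Hochschild--Pirashvili homology on suspensions and representations of $\Out(F_n)$}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{52} (2019), 761--795.

\end{thebibliography}

\end{document}
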